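\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,algorithm,algorithmic}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gap}{gap}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Optimal First-Order Rates for Convex Programs and Monotone Variational Inequalities in $\ell_p$ Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many first-order evaluations are needed to solve convex programs and monotone variational inequalities whose data are measured in $\ell_p$-norms with $p>2$. The prox-function available in this geometry is a higher power of the norm, and the known dimension-free rates deteriorate as $p$ grows. We show that the loss can be avoided by a power prox-function that remembers how far each coordinate has moved. For programs with smooth nonlinear constraints, this gives a single-loop linearized augmented Lagrangian method with the optimal rate $O(1/k)$ for all primal and dual exponents $p,q\ge2$. For monotone variational inequalities with a $\nu$-H\"older Jacobian, we prove by matching upper and lower bounds that the optimal rate of deterministic first-order methods is
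\[
k^{-\min\{1,\ \nu+(2+\nu)/p\}+o(1)} .
\]
Thus the Euclidean exponent is attainable if and only if $\nu\ge(p-2)/(p+1)$. The upper bounds are independent of the dimension for finite exponents and depend on it logarithmically for the maximum norm.
\end{abstract}

\paragraph{AMS Subject Classification:} 65K05 $\cdot$ 65K15 $\cdot$ 90C25 $\cdot$ 90C60

\tableofcontents

\section{Introduction}
The \emph{Augmented Lagrangian Method} (ALM) of Hestenes and Powell is the proximal point method applied to the dual problem \cite{Roc}. Oikonomidis, Bodard, Laude and Patrinos \cite{OBLP} analyzed the \emph{power} ALM, in which the dual prox-function is $\frac1q\|\cdot\|_q^q$ with $q\ge2$ (their $p+1$ is our $q$). They proved the rate $O(k^{1-q})$ in outer iterations and observed that the method implicitly selects a diagonal penalty matrix. Its subproblems are only H\"older smooth, however, and the total number of inner steps is not bounded in \cite{OBLP}. This raises the question of what the non-Euclidean geometry costs when every gradient is counted.

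In Euclidean geometry the answer is known. Convex programs can be solved at the rate $O(1/k)$ in first-order evaluations \cite{Xu,HA,SGW}, the same holds for Lipschitz monotone variational inequalities \cite{Nem}, and this is optimal \cite{OX}. The proofs need a strongly convex prox-function, whose size on an $\ell_p$-ball with $p>2$ grows polynomially with the dimension. Powers of the norm remove the dimension but slow the rate. With Euclidean primal variables, the power penalty combined with the universal fast gradient method \cite{Nes15} gives $k^{-1/2-1/q}$. For variational inequalities in $\ell_p$, Vyas and Bullins \cite{VB} state the rate $k^{-2/p}$ for operator evaluations, and $k^{-3/p}$ when a Lipschitz Jacobian can be evaluated as well. All these rates degrade with the exponent, and the last two vanish on the cube.

The obstacle has been overcome in special cases. Area convexity does so for bilinear box--simplex games \cite{She,JT}. Adaptive methods do so when one diagonal matrix bounds the smoothness on the whole domain \cite{ENV,XWWL}. Optimal rates have also been found for convex minimization in $\ell_p$ \cite{GN,CGM}, for high-order methods in Euclidean variational inequalities \cite{Zha}, and for Euclidean smoothness on $\ell_1$-balls \cite{Log}. None of these results covers the problems treated here.

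The paper makes the following contributions.
\begin{itemize}
\item For convex-composite problems with a smooth nonlinear inner map, primal norm $\ell_p$ and dual norm $\ell_q$, we obtain the optimal rate $O(1/k)$ with one Lagrangian gradient per iteration (Theorem~\ref{thm:alm}). If $\max\{p,q\}>2$, this rate holds for every positive choice of the two penalty parameters.
\item For monotone operators with a Lipschitz Jacobian, we obtain the rate $O(p/k)$ in $\ell_p$ and $O(\ln n/k)$ on the $n$-dimensional cube (Theorem~\ref{thm:lip}). The method never evaluates the Jacobian.
\item For $\nu$-H\"older Jacobians, we determine the optimal exponent for all $\nu\in[0,1]$ and $p\in[2,\infty]$ (Theorem~\ref{thm:main}). For $p>2$, additional smoothness therefore accelerates first-order methods, which it does not do for $p=2$.
\end{itemize}

The analysis replaces strong convexity by a bound on the \emph{square function} of the iterates, and it uses several known ideas. The scalar function underlying our prox-function is, up to normalization, that of \cite{BCLL}, and scaling coordinates by their past movement appears in \cite{ENV}. Lemma~\ref{lem:path} is a pathwise inequality of Burkholder type in the sense of \cite{BS}; such inequalities were used to design online algorithms in \cite{FRS}. Coupling terms are estimated by Krivine's lattice form of Grothendieck's inequality \cite[Theorem 1.f.14]{LT}, with a multiscale splitting in the spirit of \cite{CRS}. Our averaging follows \cite{Nes05,Cut,DN}, and for monotone operators it is related to anchoring \cite{YR}.

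Section~\ref{sec:setup} introduces the problems and the prox-function, and Section~\ref{sec:tools} proves the basic estimates. Convex programs are treated in Section~\ref{sec:alm} and variational inequalities in Section~\ref{sec:vi}. Section~\ref{sec:lower} contains the lower bounds, and Section~\ref{sec:concl} lists what remains open.

\subsection*{Notation}
We write $p^*$ for the exponent conjugate to $p$, $\cB_p(R)$ for the $\ell_p$-ball of radius $R$ around $0$, and $\Gamma_0$ for the proper, lower semicontinuous convex functions. For a matrix $J$ we set $\|J\|_{p,q}=\max\{\ip{Ju}{v}:\|u\|_p\le1,\ \|v\|_q\le1\}$. Powers, absolute values and maxima of vectors are taken coordinatewise, and $0^0=1$. The letter $C$ denotes absolute constants. For a sequence of vectors we put $\Delta z^t=z^t-z^{t-1}$, and
\[
S_p(u^t:t\in I)=\Big\|\Big(\sum\nolimits_{t\in I}(u^t)^2\Big)^{1/2}\Big\|_p
\]
is the norm of the square function. For $2\le p<\infty$ and disjoint sets $I_j\subseteq I$,
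\begin{equation}\label{eq:super}
\sum\nolimits_j S_p(u^t:t\in I_j)^p\le S_p(u^t:t\in I)^p ,
\end{equation}
because $x\mapsto x^{p/2}$ is superadditive on $[0,\infty)$.

\section{Problem classes and the power prox-function with memory}\label{sec:setup}
This section fixes the two problem classes and defines the prox-function used for both.

\subsection{Problem classes}
Let $p,q\ge2$. The first class consists of the problems
\begin{equation}\label{eq:P}
\inf_{x\in\R^n}\big\{\varphi(x)\equiv h(x)+f(x)+g(\cA(x))\big\},
\end{equation}
where $h\in\Gamma_0(\R^n)$ and $g\in\Gamma_0(\R^m)$ are known, and $f$ and $\cA$ are continuously differentiable near $X=\dom h$. We set $Y=\dom g^*$ and
\[
\Phi(x,y)=f(x)+\ip{y}{\cA(x)},\qquad \cL(x,y)=h(x)+\Phi(x,y)-g^*(y).
\]
An oracle call at $(x,y)$ returns $f(x)$, $\cA(x)$ and $\nabla_x\Phi(x,y)$. We assume, with positive constants:
\begin{itemize}
\item[(A1)] $0\in X\subseteq\cB_p(R_x)$ and $Y\subseteq\cB_q(R_y)$.
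\item[(A2)] For each $y\in Y$, the function $\Phi(\cdot,y)$ is convex on $X$, and its gradient is $L$-Lipschitz from $\ell_p$ to $\ell_{p^*}$ there.
\item[(A3)] $\|\nabla\cA(x)\|_{p,q}\le M$ and $\|\nabla\cA(x)-\nabla\cA(x')\|_{p,q}\le H\|x-x'\|_p$ on $X$.
\end{itemize}

The second class consists of variational inequalities on a known compact convex set $Z\subseteq\R^n$ with $0\in Z\subseteq\cB_p(R)$. The operator $F$ is monotone on $Z$ and continuously differentiable near $Z$. For some $\nu\in[0,1]$ it satisfies
\begin{equation}\label{eq:V}
\|\nabla F(z)\|_{p,p}\le L,\qquad \|\nabla F(z)-\nabla F(z')\|_{p,p}\le H\|z-z'\|_p^\nu\qquad(z,z'\in Z).
\end{equation}
An oracle call returns $F(z)$ only. The accuracy of $z\in Z$ is measured by
\[
\gap(z)=\max_{z'\in Z}\ip{F(z)}{z-z'}.
\]
This quantity dominates the weak gap, and also the duality gap when $F$ comes from a convex-concave function.

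Upper bounds are stated for finite exponents. The maximum norm on $\R^n$ reduces to $\bar p=\max\{2,\ln n\}$, since $\|z\|_\infty\le\|z\|_{\bar p}\le e\|z\|_\infty$. Indeed, each assumption for $p=\infty$ implies the same assumption for $\bar p$, with the radius multiplied by $e$. The same applies to $q$ and $m$.

\subsection{The prox-function}
For $\zeta\in\R$ and $s\ge0$ let
\[
\gamma(\zeta,s)=\begin{cases}\frac12s^{p-2}\zeta^2,&|\zeta|\le s,\\[2pt] \frac1p|\zeta|^p+\big(\frac12-\frac1p\big)s^p,&|\zeta|>s,\end{cases}
\qquad\text{so that}\qquad \partial_\zeta\gamma(\zeta,s)=\max\{s,|\zeta|\}^{p-2}\zeta .
\]
To a sequence $z^0=0,z^1,z^2,\dots$ we attach the \emph{memory} $s^0=0$,
\begin{equation}\label{eq:memory}
s^t=\max\Big\{s^{t-1},\ |z^t|,\ \Big(\tfrac1{2p}\sum\nolimits_{j\le t}(\Delta z^j)^2\Big)^{1/2}\Big\},
\end{equation}
and the prox-functions
\begin{equation}\label{eq:phi}
\phi_t(z)=\frac{11}{(\sqrt8R)^p}\sum_i\gamma(z_i,s_i^{t-1}).
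\end{equation}
Each $\phi_t$ is separable, strictly convex, differentiable and supercoercive, and it is known before $z^t$ is computed. The first one is a multiple of the power prox-function $\|\cdot\|_p^p$. Later ones are quadratic near the origin, with large curvature in the coordinates that have moved a lot. Over a box, the minimizer of $\phi_t$ plus a linear function is available in closed form.

\section{Basic estimates for the prox-function with memory}\label{sec:tools}
This section proves three lemmas. The first takes the place of strong convexity.

\begin{lemma}\label{lem:path}
Let $z^0=0,z^1,\dots,z^{K+1}$ be any vectors with $\|z^{K+1}\|_p\le R$. Then
\begin{equation}\label{eq:alpha}
\sum_{t=1}^K\ip{\nabla\phi_t(z^t)}{\Delta z^{t+1}}\le1-\alpha^p,\qquad \alpha:=\frac{S_p(\Delta z^t:1\le t\le K+1)}{4\sqrt p\,R}.
\end{equation}
\end{lemma}
\begin{proof}
Fix one coordinate and denote its values by $z_t,\Delta_t,s_t$. Put $T=K+1$, $\rho_0=0$ and
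\[
\rho_t=\max\{s_{t-1},|z_t|\},\qquad w_t=\rho_t^{p-2},\qquad U_t=\Big(\tfrac1{2p}\sum\nolimits_{j\le t}\Delta_j^2\Big)^{p/2}.
\]
Then $s_t^p=\max\{\rho_t^p,U_t\}$, $\rho_{t-1}\le s_{t-1}\le\rho_t$ and $|\Delta_t|\le2\rho_t$. It follows that $s_t^2\le(1+2/p)\rho_t^2$, and hence $s_t^{p-2}\le e\,w_t$. Summing the identity $2z_t\Delta_{t+1}=z_{t+1}^2-z_t^2-\Delta_{t+1}^2$ by parts gives
\begin{equation}\label{eq:parts}
\sum_{t=1}^Kw_tz_t\Delta_{t+1}=\tfrac12w_Tz_T^2-\tfrac12Q,\qquad Q=\sum_{t=1}^TQ_t,\quad Q_t=w_{t-1}\Delta_t^2+(w_t-w_{t-1})z_t^2 .
\end{equation}

We claim that $Q_t\ge\frac14w_t\Delta_t^2$. If $\rho_t=|z_t|$, this follows from $z_t^2\ge\Delta_t^2/4$. Otherwise $t\ge2$ and $w_t=s_{t-1}^{p-2}\le e\,w_{t-1}$, which also suffices. By the mean value theorem,
\[
U_t-U_{t-1}\le\tfrac14s_t^{p-2}\Delta_t^2\le eQ_t,\qquad\text{and therefore}\qquad U_T\le eQ .
\]
Since $\rho_t^p\ge U_{t-1}$, we also have $s_t^p-\rho_t^p\le U_t-U_{t-1}\le eQ_t$. If $\rho_t>s_{t-1}$, then $\rho_t=|z_t|$ and
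\[
\big(1-\tfrac2p\big)(\rho_t^p-s_{t-1}^p)\le(\rho_t^{p-2}-s_{t-1}^{p-2})\rho_t^2\le Q_t .
\]
Adding these increments yields $(1-\frac2p)\rho_T^p\le(1+e)Q\le4Q$. Young's inequality now gives
\[
w_Tz_T^2\le\big(1-\tfrac2p\big)\tfrac18\rho_T^p+\tfrac1{4p}(\sqrt8|z_T|)^p\le\tfrac12Q+\tfrac1{4p}(\sqrt8|z_T|)^p .
\]
Thus \eqref{eq:parts} is at most $\frac1{8p}(\sqrt8|z_T|)^p-\frac1{4e}U_T\le\frac1{11}\big[(\sqrt8|z_T|)^p-U_T\big]$. Multiply by $11(\sqrt8R)^{-p}$ and sum over the coordinates.
\end{proof}

The second lemma is the usual summation argument for dual averaging. The comparison point is treated as one more iterate.

\begin{lemma}\label{lem:regret}
Let $\omega\in\Gamma_0$, $0=A_0<A_1<\dots<A_K$ and $a_t=A_t-A_{t-1}$. Suppose that
\[
e^t-\xi^t-\sum\nolimits_{j\le t}v^j\in A_t\,\partial\omega(z^t)\qquad(1\le t\le K).
\]
Then for every $z\in\dom\omega$, with $z^{K+1}:=z$,
\[
\sum_{t=1}^K\big[\ip{v^t}{z^t-z}+a_t(\omega(z^t)-\omega(z))\big]\le\sum_{t=1}^K\ip{\xi^t-e^t}{\Delta z^{t+1}} .
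\]
\end{lemma}
\begin{proof}
The subgradient inequality reads
\[
\sum\nolimits_{j\le t}\big[a_j(\omega(z^{t+1})-\omega(z^t))+\ip{v^j}{\Delta z^{t+1}}\big]\ge\ip{e^t-\xi^t}{\Delta z^{t+1}}.
\]
Sum over $t$ and exchange the two sums.
\end{proof}

We use Grothendieck's inequality in the following form \cite{Kri}. For a real matrix $(J_{ij})$ and vectors $u_j,v_i$ in the unit ball of a Hilbert space,
\[
\Big|\sum J_{ij}\ip{u_j}{v_i}\Big|\le2\max_{\varepsilon_i,\varepsilon_j'\in\{\pm1\}}\sum J_{ij}\varepsilon_i\varepsilon_j'.
\]
To state the third lemma we introduce the weights and averages
\begin{equation}\label{eq:avg}
A_t=\frac{t^2}{K^2},\quad a_t=A_t-A_{t-1},\quad \hat z^t=\frac{A_{t-1}\bar z^{t-1}+a_tz^{t-1}}{A_t},\quad \bar z^t=\frac{A_{t-1}\bar z^{t-1}+a_tz^{t}}{A_t},
\end{equation}
where $\bar z^0=z^0=0$. Note that $A_t(\bar z^t-\hat z^t)=a_t\Delta z^t$.

\begin{lemma}\label{lem:groth}
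Let $u^t,v^t$, $1\le t\le K$, be vectors, and abbreviate $S_p(u)=S_p(u^t:1\le t\le K)$.
\begin{itemize}
\item[(i)] For a matrix $J$ and scalars $|\theta_t|\le\theta$, we have $\big|\sum_t\theta_t\ip{Ju^t}{v^t}\big|\le2\theta\|J\|_{p,q}S_p(u)S_q(v)$.
\item[(ii)] Let $z^0,\dots,z^K$ lie in a convex subset of $\cB_p(R)$ on which a map $\cA$ satisfies the bounds in {\rm(A3)}. Then
\[
\Big|\sum_{t=1}^KA_t\ip{\cA(\bar z^t)-\cA(\hat z^t)}{v^t}\Big|\le\frac4K(M+8HR)\,S_p(\Delta z)\,S_q(v).
\]
\end{itemize}
\end{lemma}
\begin{proof}
``(i)'': Put $u_j=(\theta_tu_j^t)_t$ and $v_i=(v_i^t)_t$ in $\R^K$. The sum equals $\sum J_{ij}\ip{u_j}{v_i}$. Apply Grothendieck's inequality to the matrix $(J_{ij}\|u_j\|_2\|v_i\|_2)$ and the normalized vectors.

``(ii)'': Let $J_t=\int_0^1\nabla\cA((1-\theta)\hat z^t+\theta\bar z^t)\,d\theta$. The sum equals $\sum_ta_t\ip{J_t\Delta z^t}{v^t}$. From \eqref{eq:avg} we obtain
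\begin{equation}\label{eq:slow}
A_{t+1}\hat z^{t+1}=A_t\hat z^t+a_t\Delta z^t+a_{t+1}z^t .
\end{equation}
Since $a_t\le a_{t+1}\le2A_{t+1}/(t+1)$, both $\hat z^{t+1}-\hat z^t$ and $\bar z^{t+1}-\bar z^t$ have norm at most $8R/(t+1)$. Hence $\|J_{t+1}-J_t\|_{p,q}\le8HR/(t+1)$.

Now write $J_t=J_K+\sum_{j=t}^{K-1}(J_j-J_{j+1})$. The $j$-th difference occurs only for $t\le j$, where $a_t\le2j/K^2$. By (i), the sum is at most
\[
2\Big(\frac{2M}K+\sum_{j<K}\frac{2j}{K^2}\cdot\frac{8HR}{j+1}\Big)S_p(\Delta z)S_q(v). \qedhere
\]
\end{proof}

\section{The linearized power augmented Lagrangian method with memory}\label{sec:alm}
In this section we solve \eqref{eq:P}. Let $\phi_t^x$ be the prox-function \eqref{eq:phi} built from the primal iterates with $(p,R_x)$, and let $\phi_t^y$ be the one built from the multipliers with $(q,R_y)$.

\begin{algorithm}
\caption{Linearized power ALM with memory}\label{alg:alm}
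\begin{algorithmic}
\REQUIRE $K\ge1$ and $\Lambda_x,\Lambda_y>0$. Set $x^0=0$, $y^0=0$, and define $A_t,a_t,\hat x^t,\bar x^t$ by \eqref{eq:avg}.
\FOR{$t=1,\dots,K$}
\STATE $y^t=\argmax_y\ A_t\big[\ip{y}{\cA(\hat x^t)}-g^*(y)\big]-\Lambda_y\phi_t^y(y)$
\STATE $x^t=\argmin_x\ \sum_{j\le t}a_j\ip{\nabla_x\Phi(\hat x^j,y^j)}{x}+A_th(x)+\Lambda_x\phi_t^x(x)$
\ENDFOR
\RETURN $\bar x^K$ and $\bar y^K=\sum_ta_ty^t$.
\end{algorithmic}
\end{algorithm}

Each iteration evaluates $\cA$ once and $\nabla_x\Phi$ once. To see the multiplier update, take affine equality constraints, so that $g^*$ is the indicator of $\cB_q(R_y)$. While this bound is inactive, \eqref{eq:slow} gives
\[
\Lambda_y\nabla\phi^y_{t+1}(y^{t+1})=\Lambda_y\nabla\phi^y_t(y^t)+a_{t+1}\cA(x^t)+a_t\big(\cA(x^t)-\cA(x^{t-1})\big).
\]
Unlike the implicit penalty matrix of \cite[Section 4.5]{OBLP}, the diagonal weights here are explicit and accumulate over the iterations.

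\begin{theorem}\label{thm:alm}
Assume {\rm(A1)--(A3)} and put
\[
c_1=\frac{32pLR_x^2}{K^{1+2/p}},\qquad c_2=\frac{64\sqrt{pq}\,(M+8HR_x)R_xR_y}{K}.
\]
The quantity $\mathcal G_K=\sup_{x\in X,\,y\in Y}\big[\cL(\bar x^K,y)-\cL(x,\bar y^K)\big]$ dominates $\varphi(\bar x^K)-\inf\varphi$ and satisfies:
\begin{itemize}
\item[(i)] If $\Lambda_x=c_1+c_2/2$ and $\Lambda_y=c_2/2$, then $\mathcal G_K\le2(c_1+c_2)$.
\item[(ii)] If $\max\{p,q\}>2$, and $\Lambda_x=\lambda_x/K$, $\Lambda_y=\lambda_y/K$ with arbitrary $\lambda_x,\lambda_y>0$, then $\mathcal G_K=O(1/K)$, uniformly in $m$ and $n$.
\end{itemize}
\end{theorem}
\begin{proof}
The first assertion follows from $\varphi=\sup_y\cL(\cdot,y)$. Fix $x^{K+1}=x\in X$ and $y^{K+1}=y\in Y$. Let $\alpha$ and $\beta$ be the quantities \eqref{eq:alpha} for the primal and the dual sequence. Put
\[
v^t=a_t\nabla_x\Phi(\hat x^t,y^t),\qquad r^t=A_t\cA(\bar x^t)-A_{t-1}\cA(\bar x^{t-1}).
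\]
Apply the descent lemma to $\Phi(\cdot,y^t)$ between $\hat x^t$ and $\bar x^t$. Then bound its linearization at $\bar x^{t-1}$ and at $x$ by convexity. Since $a_t^2/A_t\le4/K^2$, this gives
\[
A_t\Phi(\bar x^t,y^t)-A_{t-1}\Phi(\bar x^{t-1},y^t)\le a_t\Phi(x,y^t)+\ip{v^t}{x^t-x}+\tfrac{2L}{K^2}\|\Delta x^t\|_p^2 .
\]
By H\"older's inequality and \eqref{eq:super}, $\sum_t\|\Delta x^t\|_p^2\le K^{1-2/p}S_p(\Delta x)^2$. Summation therefore yields
\begin{equation}\label{eq:one}
f(\bar x^K)+\sum\nolimits_t\ip{r^t}{y^t}\le\sum\nolimits_ta_t\Phi(x,y^t)+\sum\nolimits_t\ip{v^t}{x^t-x}+c_1\alpha^2 .
\end{equation}

The primal update satisfies the hypothesis of Lemma~\ref{lem:regret} with $\omega=h$, $e^t=0$ and $\xi^t=\Lambda_x\nabla\phi^x_t(x^t)$. By Lemma~\ref{lem:path},
\begin{equation}\label{eq:two}
\sum\nolimits_t\ip{v^t}{x^t-x}+\sum\nolimits_ta_th(x^t)-h(x)\le\Lambda_x(1-\alpha^p).
\end{equation}
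The dual update satisfies it with $\omega=g^*$, the vectors $-r^t$, $e^t=A_t(\cA(\hat x^t)-\cA(\bar x^t))$ and $\xi^t=\Lambda_y\nabla\phi^y_t(y^t)$. By Lemmas~\ref{lem:path} and~\ref{lem:groth}(ii),
\begin{equation}\label{eq:three}
\ip{\cA(\bar x^K)}{y}-\sum\nolimits_t\ip{r^t}{y^t}+\sum\nolimits_ta_tg^*(y^t)-g^*(y)\le\Lambda_y(1-\beta^q)+c_2\alpha\beta .
\end{equation}
Adding \eqref{eq:one}--\eqref{eq:three} and using the convexity of $h$ and $g^*$, we arrive at
\[
\cL(\bar x^K,y)-\cL(x,\bar y^K)\le\Lambda_x(1-\alpha^p)+\Lambda_y(1-\beta^q)+c_1\alpha^2+c_2\alpha\beta .
\]

``(i)'': We have $c_1\alpha^2+c_2\alpha\beta\le\Lambda_x\alpha^2+\Lambda_y\beta^2\le\Lambda_x(1+\alpha^p)+\Lambda_y(1+\beta^q)$.

``(ii)'': Since $Kc_1\to0$, eventually $Kc_1\alpha^2\le\frac12\lambda_x(1+\alpha^p)$ for all $\alpha\ge0$. The number $Kc_2$ does not depend on $K$. As $1/p+1/q<1$, the function $Kc_2\alpha\beta-\frac12\lambda_x\alpha^p-\lambda_y\beta^q$ is bounded above.
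\end{proof}

\begin{example}[nonlinear inequality constraints]
Consider minimizing $h+f$ subject to $\cA(x)\le0$, where $f$ and the components of $\cA$ are convex. Suppose that there is a solution with value $\varphi^\star$ and a multiplier $y^\star$, and let $R_y\ge2\|y^\star\|_q$. Take $g=R_y\|(\cdot)_+\|_{q^*}$, so that $Y=\R^m_+\cap\cB_q(R_y)$. Splitting $y=y_+-y_-$ shows that (A2) implies the second bound in (A3) with $H=4L/R_y$.

Every $x$ satisfies $(h+f)(x)\ge\varphi^\star-\frac12R_y\|\cA(x)_+\|_{q^*}$. Hence Theorem~\ref{thm:alm}(i) gives
\[
\max\Big\{|(h+f)(\bar x^K)-\varphi^\star|,\ \tfrac12R_y\|\cA(\bar x^K)_+\|_{q^*}\Big\}\le2(c_1+c_2).
\]
No second derivatives are required.
\end{example}

\section{Monotone variational inequalities}\label{sec:vi}
We now turn to the class \eqref{eq:V}. Monotonicity enters only through the next lemma.

\begin{lemma}\label{lem:mono}
Let $G$ be monotone on $Z$, and let $z^1,\dots,z^K\in Z$ have the averages \eqref{eq:avg}. Put $v^t=A_tG(\bar z^t)-A_{t-1}G(\bar z^{t-1})$. Then for every $z$,
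\[
\ip{G(\bar z^K)}{\bar z^K-z}\le\sum\nolimits_{t}\ip{v^t}{z^t-z}.
\]
\end{lemma}
\begin{proof}
We have $A_t(z^t-\bar z^t)=A_{t-1}(z^t-\bar z^{t-1})=\frac{A_tA_{t-1}}{a_t}\Delta\bar z^t$. Therefore
\[
\ip{v^t}{z^t}-A_t\ip{G(\bar z^t)}{\bar z^t}+A_{t-1}\ip{G(\bar z^{t-1})}{\bar z^{t-1}}=\tfrac{A_tA_{t-1}}{a_t}\ip{G(\bar z^t)-G(\bar z^{t-1})}{\Delta\bar z^t}\ge0 .
\]
Sum over $t$ and use $\sum_tv^t=G(\bar z^K)$.
\end{proof}

\subsection{The Euclidean rate under a Lipschitz Jacobian}
With the averages \eqref{eq:avg}, consider the iteration
\begin{equation}\label{eq:single}
z^t=\argmin_{z\in Z}\ A_t\ip{F(\hat z^t)}{z}+\Lambda\phi_t(z),\qquad t=1,\dots,K .
\end{equation}
It evaluates $F$ once per step.

\begin{theorem}\label{thm:lip}
Let \eqref{eq:V} hold with $\nu=1$, and take $\Lambda=64p(L+8HR)R^2/K$. Then
\[
\gap(\bar z^K)\le\frac{128\,p\,(L+8HR)R^2}{K}.
\]
\end{theorem}
\begin{proof}
Fix $z^{K+1}=z\in Z$ and let $v^t$ be as in Lemma~\ref{lem:mono} for $G=F$. Lemma~\ref{lem:regret} applies with $\omega$ the indicator of $Z$, $e^t=A_t(F(\bar z^t)-F(\hat z^t))$ and $\xi^t=\Lambda\nabla\phi_t(z^t)$. Together with Lemmas~\ref{lem:mono}, \ref{lem:path} and~\ref{lem:groth}(ii), it gives
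\[
\ip{F(\bar z^K)}{\bar z^K-z}\le\Lambda(1-\alpha^p)+\Lambda\alpha^2\le2\Lambda . \qedhere
\]
\end{proof}

\subsection{The sharp rate under a H\"older Jacobian}
For smaller $\nu$, the query points have to cluster on many scales, so that the Jacobian varies little within most blocks of iterations. We achieve this by applying the averaging recursively.

Let $b\ge2$, $d\ge1$ and $K=b^d$. Consider the tree whose root is $\{1,\dots,K\}$ and in which every interval with more than one element is split into $b$ equal consecutive children. In this subsection $A_j=j^2/b^2$ and $a_j=A_j-A_{j-1}$.

For $1\le l\le d$, let $t_l$ be the largest multiple of $b^{d-l}$ that does not exceed $t$. With $\Psi=\|\cdot\|_p^p$, define
\[
\psi_t(z)=\frac1{dR^p}\sum_{l=1}^d\begin{cases}\Psi(z),&t_l=t,\\ \ip{\nabla\Psi(z^{t_l})}{z},&t_l<t.\end{cases}
\]
The method sets $z^0=0$ and calls Algorithm~\ref{alg:rec} on the root with $G=F$. All calls share the sequences $z^t$ and $v^t$.

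\begin{algorithm}
\caption{$\mathrm{Solve}(I,G)$}\label{alg:rec}
\begin{algorithmic}
\IF{$I=\{t\}$}
\STATE $z^t=\argmin_{z\in Z}\ \ip{\sum_{j<t}v^j+G(z^{t-1})}{z}+\Lambda\big(\phi_t(z)+\psi_t(z)\big)$
\STATE Set $v^t=G(z^t)$ and return $z^t$.
\ELSE
\STATE Set $\bar u_0=0$, and let $I_1,\dots,I_b$ be the children of $I$.
\FOR{$j=1,\dots,b$}
\STATE Define $G_j(z)=A_jG\big((A_{j-1}\bar u_{j-1}+a_jz)/A_j\big)-A_{j-1}G(\bar u_{j-1})$.
\STATE Set $u_j=\mathrm{Solve}(I_j,G_j)$ and $\bar u_j=(A_{j-1}\bar u_{j-1}+a_ju_j)/A_j$.
\ENDFOR
\STATE Return $\bar u_b$.
\ENDIF
\end{algorithmic}
\end{algorithm}

Once the vectors $G(\bar u_{j-1})$ are stored, evaluating any of these operators costs one evaluation of $F$. There are two evaluations per leaf and one stored vector per node below the root. The method therefore makes at most $4K$ oracle calls.

\begin{theorem}\label{thm:holder}
Let \eqref{eq:V} hold and put $\kappa=\nu+(2+\nu)/p$.
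\begin{itemize}
\item[(i)] If $\kappa\le1$ and $\Lambda=64p\,4^dd^3b^2\big(LR^2/K+HR^{2+\nu}/K^\kappa\big)$, then the output has gap at most $3\Lambda$.
\item[(ii)] For every $\nu\in[0,1]$ and every $k\ge C$, a point with
\[
\gap\le p\,e^{C\sqrt{\ln k}}\Big(\frac{LR^2}k+\frac{HR^{2+\nu}}{k^{\min\{1,\kappa\}}}\Big)
\]
can be computed with $k$ evaluations of $F$.
\end{itemize}
\end{theorem}
\begin{proof}
``(i)'': Let $G_I$ and $u_I$ be the input and output of the call on the node $I$, and put $I^-=\min I-1$. Every $G_I$ is monotone on $Z$, and $u_I$ is a convex combination of the points $z^t$, $t\in I$. Fix $z^{K+1}=z\in Z$.

\emph{Step 1: the gap.} Lemma~\ref{lem:mono} and induction from the leaves give
\[
\ip{G_I(u_I)}{u_I-z}\le\sum\nolimits_{t\in I}\ip{v^t}{z^t-z}
\]
for all nodes. Put $e^t=G_{\{t\}}(z^t)-G_{\{t\}}(z^{t-1})$ and
\[
\beta^p=\frac1{d(2R)^p}\sum_{I\ne\mathrm{root}}\|z^{\max I}-z^{I^-}\|_p^p .
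\]
Uniform convexity \cite[Lemma 3.1]{OBLP} states that
\[
\ip{\nabla\Psi(x)}{x'-x}\le\Psi(x')-\Psi(x)-2^{2-p}\Psi(x'-x).
\]
For each $l$, apply this along the iterates indexed by $0,b^{d-l},2b^{d-l},\dots,K,K+1$. Since $\nabla\Psi(0)=0$, summation gives $\sum_t\ip{\nabla\psi_t(z^t)}{\Delta z^{t+1}}\le1-\beta^p$. By Lemmas~\ref{lem:regret} and~\ref{lem:path}, the output $u$ of the root satisfies
\begin{equation}\label{eq:root}
\ip{F(u)}{u-z}\le\Lambda(2-\alpha^p-\beta^p)+\Big|\sum\nolimits_t\ip{e^t}{\Delta z^{t+1}}\Big| .
\end{equation}

\emph{Step 2: the Jacobians.} Let $I$ be the node of depth $l$ reached through the children $j_1,\dots,j_l$. By induction, $\nabla G_I(x)=W_I\nabla F(T_Ix)$ with an affine map $T_I:Z\to Z$ whose linear part is $c_I\,\mathrm{id}$, where
\[
W_I=\prod\nolimits_{i\le l}a_{j_i},\qquad c_I=\prod\nolimits_{i\le l}a_{j_i}/A_{j_i}.
\]
Since $a_j\le2j/b^2$ and $a_j/A_j\le2/j$, we have $a_j\le2/b$ and $a_j(a_j/A_j)^\nu\le4b^{-1-\nu}$. Consequently
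\begin{equation}\label{eq:weights}
W_{\{t\}}\le2^d/K,\qquad W_{\{t\}}c_I^\nu\le4^db^{-l\nu}/K\qquad(t\in I).
\end{equation}

For an inner node put $J_I=\nabla F(T_Iz^{I^-})$. For a leaf let $J_{\{t\}}$ be the average of $\nabla F\circ T_{\{t\}}$ over the segment $[z^{t-1},z^t]$. Then $e^t=W_{\{t\}}J_{\{t\}}\Delta z^t$.

If $I'$ is a child of $I$, then $J_{I'}$ is an average of values of $\nabla F\circ T_I$ on the convex hull of $\{z^t:I^-\le t\le\max I\}$. Hence
\begin{equation}\label{eq:child}
\|J_{I'}-J_I\|_{p,p}\le H(c_Io_I)^\nu,\qquad o_I:=\max_{t\in I}\|z^t-z^{I^-}\|_p .
\end{equation}
Every initial segment of $I$ is a disjoint union of at most $db$ nodes strictly below $I$. Distinct nodes of the same depth have no common descendants. Thus, for each $l<d$,
\begin{equation}\label{eq:osc}
\Big(\sum_{\operatorname{depth}I=l}o_I^p\Big)^{1/p}\le db\cdot2Rd^{1/p}\beta\le2d^2bR\beta .
\end{equation}

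\emph{Step 3: the error term.} Put $S=4\sqrt pR\alpha$, $S_I=S_p(\Delta z^t:t\in I)$ and $S_I'=S_p(\Delta z^{t+1}:t\in I)$. Write $J_{\{t\}}$ as $J_{\rm root}$ plus the differences $J_{I'}-J_I$ along the path to $t$.

By Lemma~\ref{lem:groth}(i) and \eqref{eq:weights}, the root contributes at most $2^{d+1}LS^2/K$ to the last term in \eqref{eq:root}. Next apply the same lemma on each of the $b$ children of a node, using \eqref{eq:weights} and \eqref{eq:child}. The nodes of depth $l$ then contribute at most
\[
\frac{2\cdot4^db\,H}{K}\,b^{-l\nu}\sum_{\operatorname{depth}I=l}o_I^\nu S_IS_I'
\le\frac{2\cdot4^db\,H}{K}\,b^{l(1-\kappa)}(2d^2bR\beta)^\nu S^2 .
\]
Here we used H\"older's inequality on $b^l$ terms, which is allowed because $\kappa\le1$ implies $2+\nu\le p$, followed by \eqref{eq:super} and \eqref{eq:osc}.

Since $b^{l(1-\kappa)}\le K^{1-\kappa}$, summation over $l<d$ bounds the last term in \eqref{eq:root} by
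\[
\Lambda\max\{1,\alpha,\beta\}^{2+\nu}\le\Lambda(1+\alpha^p+\beta^p).
\]
This proves (i).

``(ii)'': If $\kappa>1$, replace $\nu$ by the smaller number $\nu_*=(p-2)/(p+1)$, for which $\kappa=1$, and replace $H$ by $H(2R)^{\nu-\nu_*}$. Now apply (i) with $d=\lceil\sqrt{\ln k}\rceil$ and $b=\lfloor(k/4)^{1/d}\rfloor$. For large $k$ we have $2\le b\le e^{\sqrt{\ln k}}$ and $2^{-d}k/4\le K\le k/4$.
\end{proof}

\section{Lower complexity bounds}\label{sec:lower}
This section shows that the preceding exponents cannot be improved. We consider deterministic methods that make $k$ oracle calls at arbitrary points and then output a feasible point. The exponents $p,q$ may be infinite.

A map $G:\R^N\to\R^N$ is a \emph{chain} if, for each $j\ge0$, the condition $w_i=0$ for all $i>j$ implies $G_i(w)=0$ for all $i>j+1$. We hide chains by the resisting oracle technique of \cite{NY,GN}.

Split the coordinates of $\R^{N(k+2)}$ into $N$ blocks of size $k+2$. Call a matrix $P$ \emph{$p$-admissible} if it has $N$ rows and its $j$-th row is a unit vector of $\ell_{p^*}$ supported on the $j$-th block. Such a matrix maps $\cB_p(R)$ onto $\cB_p(R)$ and satisfies $\|P^\top v\|_{p^*}=\|v\|_{p^*}$.

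\begin{lemma}\label{lem:resist}
Let $G$ be a chain and $N\ge k+1$. For every method there is a $p$-admissible $P$ such that its output $z$ on the operator $P^\top G(P\,\cdot)$ satisfies $(Pz)_N=0$.
\end{lemma}
\begin{proof}
After the $t$-th query $z^t$, choose the $t$-th row orthogonal to $z^1,\dots,z^t$. After the output, choose all remaining rows orthogonal to all $k+1$ points. The block size makes these choices possible. Then $(Pz^t)_i=0$ for $i\ge t$, so the $t$-th answer depends only on the first $t$ rows. The answers are therefore consistent with the final matrix.
\end{proof}

The nonlinear hard instance is provided by the next proposition, which is proved in Appendix~\ref{app:hard}.

\begin{proposition}\label{prop:hard}
Let $N=2^{l-1}\ge2$. There are a monotone chain $G$ of class $C^2$ on $\R^N$ and a number $1\le\delta\le Cl^C$ such that:
\begin{itemize}
\item[(i)] $\|\nabla G(w)\|_{\infty,\infty}\le Cl^C$ and $\|\nabla G(w)-\nabla G(w')\|_{\infty,\infty}\le Cl^CN\|w-w'\|_\infty$ for all $w,w'$;
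\item[(ii)] $\ip{G(w)}{w-5\delta\mathbf 1}\ge1$ whenever $w_N=0$.
\end{itemize}
\end{proposition}

\begin{theorem}\label{thm:lower}
Let $k\ge2$. For every method there are instances, in dimensions at most $2(k+2)^2$, on which its output satisfies, respectively:
\begin{itemize}
\item[(i)] $\varphi(x)-\inf\varphi\ge MR_xR_y/(2k+2)$, with $f=0$ and $\cA$ affine;
\item[(ii)] $\gap(z)\ge LR^2/(8k+8)$, with $Z=\cB_p(R)$ and $F$ affine;
\item[(iii)] $\gap(z)\ge C^{-1}(\ln k)^{-C}\min\{LR^2k^{-2/p},\ HR^{2+\nu}k^{-\kappa}\}$, with $Z=\cB_p(R)$ and $F$ satisfying \eqref{eq:V}.
\end{itemize}
\end{theorem}
\begin{proof}
For the first two items let $N=k+1$ and $G_i(w)=w_i-w_{i-1}$, where $w_0:=1$. This is a monotone affine chain with $G(\mathbf 1)=0$ and $\|\nabla G\|_{p,q}\le2N^{1-1/p-1/q}$. If $w_N=0$, the entries of $G(w)$ sum to $-1$, so $\|G(w)\|_{q^*}\ge N^{-1/q}$.

``(i)'': Take $\cA(x)=Q^\top G(Px)$ with a $p$-admissible $P$ and a $q$-admissible $Q$. Let $h$ be the indicator of $\cB_p(N^{1/p})$ and $g=\|\cdot\|_{q^*}$. Choose the rows of both matrices as in Lemma~\ref{lem:resist}, using the $x$-queries for $P$ and the $y$-queries for $Q$. Since $\nabla G^\top$ is upper triangular, the $t$-th answer again depends only on the first $t$ rows.

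The output has $\varphi(x)\ge N^{-1/q}$, whereas $\inf\varphi=0$. For this instance one can take $MR_xR_y=2N^{1-1/q}$, and rescaling gives the claim.

``(ii)'': Apply Lemma~\ref{lem:resist} on $\cB_p(2N^{1/p})$ and put $w=Pz$. Let $v$ be a unit vector of $\ell_p$ with $\ip{G(w)}{v}=\|G(w)\|_{p^*}$. By monotonicity,
\[
\gap(z)\ge\ip{G(w)}{w-\mathbf 1+N^{1/p}v}\ge1.
\]
Here one can take $LR^2=8N$, and rescaling gives the claim.

``(iii)'': Take $G$ from Proposition~\ref{prop:hard} with $k+1\le N\le2k+2$, and put $R_0=5\delta N^{1/p}$. By Lemma~\ref{lem:resist}, the output has gap at least $1$ for $F_0=P^\top G(P\,\cdot)$ on $\cB_p(R_0)$.

Since $\|\cdot\|_\infty\le\|\cdot\|_p$, interpolating the two bounds in Proposition~\ref{prop:hard}(i) shows that $F_0$ satisfies \eqref{eq:V} with $L_0=Cl^C$ and $H_0=Cl^CN^\nu$. Put
\[
\theta=\min\Big\{\frac{LR^2}{L_0R_0^2},\ \frac{HR^{2+\nu}}{H_0R_0^{2+\nu}}\Big\},\qquad F(z)=\theta\frac{R_0}RF_0\Big(\frac{R_0}Rz\Big).
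\]
Then $F$ satisfies \eqref{eq:V} on $\cB_p(R)$, and all gaps are multiplied by $\theta$.
\end{proof}

Item (i) shows that Theorem~\ref{thm:alm} has the optimal order in $k$. It also shows that the dependence on $M$, $R_x$ and $R_y$ is optimal, up to factors depending on $p$ and $q$, whenever $HR_x\le M$ and $c_1\le c_2$. Item (ii) does the same for Theorem~\ref{thm:lip} when $HR\le L$.

To summarize the results for variational inequalities, let $\mathcal E_k$ be the smallest worst-case gap that deterministic methods attain with $k$ evaluations on the class \eqref{eq:V}. For $p<\infty$ the dimension is unrestricted. For $p=\infty$ we allow $n\le k^3$.

\begin{theorem}\label{thm:main}
Let $p\in[2,\infty]$, $\nu\in[0,1]$ and $\kappa=\nu+(2+\nu)/p$.
\begin{itemize}
\item[(i)] For fixed $L,H,R>0$, we have $\mathcal E_k=k^{-\min\{1,\kappa\}+o(1)}$.
\item[(ii)] If $\kappa\le1$, then uniformly in $L,H,R>0$,
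\[
\mathcal E_k=k^{o(1)}\Big(\frac{LR^2}k+\min\Big\{\frac{LR^2}{k^{2/p}},\ \frac{HR^{2+\nu}}{k^\kappa}\Big\}\Big).
\]
\end{itemize}
\end{theorem}
\begin{proof}
The lower bounds follow from Theorem~\ref{thm:lower}(ii) and (iii), since $\kappa\ge2/p$. The upper bounds follow from Theorem~\ref{thm:holder}(ii), applied once to $(\nu,H)$ and once to the pair $(0,2L)$, for which \eqref{eq:V} always holds. For $p=\infty$ we use the exponent $\bar p=O(\ln k)$, which only increases $\kappa$.
\end{proof}

\section{Conclusion}\label{sec:concl}
Adding a coordinatewise memory to the power prox-function removes the loss in rate caused by $\ell_p$ geometry, provided that the coupling between the variables changes regularly enough. For convex programs the usual smoothness of the constraints suffices, and the optimal total complexity is $O(1/\varepsilon)$. For monotone variational inequalities the threshold is the H\"older exponent $(p-2)/(p+1)$ of the Jacobian, and below it we have identified the exact exponent.

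Some questions are not settled here. The bounds in Theorem~\ref{thm:main} differ by a factor $e^{O(\sqrt{\ln k})}$, and the lower bounds cover deterministic methods only. The operator of Proposition~\ref{prop:hard} is not built from a saddle function, so convex-concave problems may admit better exponents when $\kappa<1$. Finally, the constants have not been optimized and the methods have not been tested numerically.

\appendix
\section{Missing proofs}
\subsection{Proof of Proposition~\ref{prop:hard}}\label{app:hard}
We define $G$ through the solution of a strongly monotone problem on the unit simplex $\Sigma\subset\R^N$.

\emph{Construction.} Let $(Tv)_i=\sum_{j\ge i}v_j$ for $1\le i\le N+1$. Let $U$ be the upper triangular matrix with
\[
\ip{Uv}{v}=\sum_I\Big(\sum_{i\in I}v_i\Big)^2,
\]
where $I$ runs over the dyadic subintervals of $\{1,\dots,N\}$. Its entries lie in $[0,2l]$. Every set $\{i,\dots,N\}$ is a disjoint union of at most $l$ dyadic intervals, so $\ip{Uv}{v}\ge\|Tv\|_\infty^2/l$. Put
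\[
r=2l+1,\qquad\Gamma=9rl,\qquad\delta=2l^2\Gamma+2,\qquad(Vv)_i=l\Gamma(Uv)_i-\delta\big((Tv)_i+(Tv)_{i+1}\big).
\]
We have $\sum_iv_i((Tv)_i+(Tv)_{i+1})=(Tv)_1^2$. Hence $\ip{Vv}{v}\ge\Gamma\|Tv\|_\infty^2$ whenever $\sum_iv_i=0$. For $u\in\Sigma$ define
\[
\tau_i=u_i^{1/r},\qquad m_i=(Tu)_i+1/N,\qquad\Theta_i(u)=m_i\tau_i+i/N+(Vu)_i .
\]

\emph{Strong monotonicity.} Distinguishing $\tau_i\ge1/2$ from $\tau_i<1/2$ gives $\tau_i^{r-3}\le8u_i+N^{-2}$. Moreover,
\[
\sum\nolimits_iu_i/m_i\le\sum\nolimits_i\ln(m_i/m_{i+1})=\ln(N+1)\le l.
\]
It follows that $\sum_ir\tau_i^{r-3}/m_i\le\Gamma$.

Let $\Omega$ be the support of $u$. For $v$ supported on $\Omega$ with $\sum_iv_i=0$, put
\[
E(v)=\sum_{i\in\Omega}\frac{m_iv_i^2}{r\tau_i^{r-1}},\qquad(Dv)_i=\frac{m_iv_i}{r\tau_i^{r-1}}+\tau_i(Tv)_i+(Vv)_i\quad(i\in\Omega).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\|v\|_1\le\sum\nolimits_{i\in\Omega}|v_i|/\tau_i\le\sqrt{\Gamma E(v)},
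\end{equation}
and therefore
\begin{equation}\label{eq:coer}
\ip{Dv}{v}\ge E(v)-\|Tv\|_\infty\|v\|_1+\Gamma\|Tv\|_\infty^2\ge E(v)-\frac{\|v\|_1^2}{4\Gamma}\ge\frac{E(v)}2 .
\end{equation}
On the relative interior of $\Sigma$, $D$ is the derivative of $\Theta$. By integration and continuity,
\[
\ip{\Theta(u)-\Theta(u')}{u-u'}\ge\|u-u'\|_1^2/(2\Gamma)\qquad(u,u'\in\Sigma).
\]

Consequently, for each $w\in\R^N$ there are a unique $u=u(w)\in\Sigma$ and a unique $\sigma\in\R$ with
\begin{equation}\label{eq:kkt}
w_i+\Theta_i(u)\ge\sigma\ \text{ for all }i,\qquad\text{with equality if }u_i>0 .
\end{equation}
Set $G(w)=-u(w)$. Comparing \eqref{eq:kkt} for $w$ and $w'$ gives
\[
\ip{G(w)-G(w')}{w-w'}\ge\|G(w)-G(w')\|_1^2/(2\Gamma).
\]
Thus $G$ is monotone and $2\Gamma$-Lipschitz from $\ell_\infty$ to $\ell_1$.

\emph{Chain property.} Let $w_i=0$ for all $i>j$. Suppose that the largest index $i$ in the support of $u$ satisfies $i\ge j+2$. Then $\sigma=\Theta_i(u)\ge i/N-\delta u_i$. On the other hand, $(Uu)_{j+1}\le2l(Tu)_{j+1}$ and the choice of $\delta$ give
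\[
\sigma\le\Theta_{j+1}(u)\le\frac{j+2}N-(Tu)_{j+1}-\delta(Tu)_{j+2}<\frac iN-\delta u_i .
\]
This is a contradiction, so $G$ is a chain.

\emph{Item (ii).} If $w_N=0$, then $\sigma\le\Theta_N(u)\le\delta+1$. Since $\Theta_i\ge-2\delta$, every $i\in\Omega$ has $w_i=\sigma-\Theta_i(u)\le4\delta$. Hence $\ip{G(w)}{w-5\delta\mathbf 1}=5\delta-\ip uw\ge\delta$.

\emph{Item (i).} The first bound follows from the Lipschitz estimate once $G$ is known to be differentiable. Allow $\tau_i\le0$ outside $\Omega$. Then \eqref{eq:kkt} is equivalent to the system
\begin{equation}\label{eq:sys}
m_i\tau_i+i/N+(Vu)_i+w_i=\sigma\quad(1\le i\le N),\qquad\sum\nolimits_iu_i=1,\qquad\text{where }u=(\tau_+)^r,
\end{equation}
in the unknowns $(\tau,\sigma)$. It is of class $C^2$ because $r\ge5$.

Let $(\dot\tau,\dot\sigma)$ lie in the kernel of its linearization. Then $v=r\tau_+^{r-1}\dot\tau$ is supported on $\Omega$, has zero sum, and satisfies $Dv=\dot\sigma\mathbf 1$ on $\Omega$. By \eqref{eq:coer} we get $v=0$, then $\dot\sigma=0$, and finally $m_i\dot\tau_i=0$ for all $i$. The implicit function theorem shows that $u(\cdot)$ is of class $C^2$.

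Now differentiate \eqref{eq:sys} along a line whose direction satisfies $\|\dot w\|_\infty\le1$. We know that $\|\dot u\|_1\le2\Gamma$. Therefore
\[
|m_i\dot\tau_i-\dot\sigma|\le\eta:=1+2\Gamma(1+3\delta)\qquad(i\in\Omega).
\]
Because $\sum_{i\in\Omega}\tau_i^{r-1}\dot\tau_i=0$, some $\dot\tau_i$ with $i\in\Omega$ is nonnegative and some is nonpositive. Hence $|\dot\sigma|\le\eta$, and $|\dot\tau_i|\le2\eta/m_i\le2\eta N$ on $\Omega$.

The vector $\ddot u$ is supported on $\Omega$ and has zero sum. On $\Omega$ it equals $r\tau^{r-1}\ddot\tau+r(r-1)\tau^{r-2}\dot\tau^2$. A second differentiation of \eqref{eq:sys} thus gives
\[
(D\ddot u)_i=\ddot\sigma-2\dot m_i\dot\tau_i+(r-1)m_i\dot\tau_i^2/\tau_i\qquad(i\in\Omega).
\]
The last two terms together are at most $\eta'N/\tau_i$ in absolute value, where $\eta'=8\Gamma\eta+4r\eta^2$. Take the inner product with $\ddot u$ and use \eqref{eq:coer} and \eqref{eq:cs}. This yields
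\[
\tfrac12E(\ddot u)\le\eta'N\sqrt{\Gamma E(\ddot u)},\qquad\text{and hence}\qquad\|\ddot u\|_1\le2\eta'\Gamma N .
\]
By polarization, the second derivative of $G$ has norm at most $4\eta'\Gamma N$ as a bilinear map from $\ell_\infty\times\ell_\infty$ to $\ell_1$. The numbers $\Gamma$, $\delta$ and $\eta'$ are polynomials in $l$, which completes the proof. \qed

\end{document}
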